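\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[letterpaper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\odd}{odd}

\begin{document}

\title{Words avoiding patterns over logarithmic alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{pattern} is a word whose letters are treated as variables. A word \emph{avoids} a pattern if none of its factors arises from the pattern by substituting nonempty words for the variables. The \emph{avoidability index} of a pattern is the least number of letters in an infinite word avoiding it. For example, the index of $xx$ is three.

How large can the index of an avoidable pattern with $n$ variables be? The upper bounds known since the 1989 work of Baker, McNulty, and Taylor are linear in $n$. We prove that fewer than $\log_2n+\log_2\log_2n+14$ letters always suffice, and that this is optimal up to the additive constant.

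The upper bound combines \emph{Zimin words} with a compression argument. The lower bound rests on a way of expressing \emph{word equations} by patterns. The same device shows that recognizing unavoidable patterns is NP-complete, which settles the complexity problem listed in Currie's 2005 survey.
\end{abstract}

\maketitle

\section{Introduction}\label{Section Introduction}

In this paper we determine, up to an additive constant, how many letters may be needed to avoid a pattern with a given number of variables. A \emph{pattern} is a nonempty finite word whose letters are called \emph{variables}. All morphisms below are \emph{nonerasing}, that is, they send every variable to a nonempty word. A pattern $P$ \emph{occurs} in a word $X$ if $h(P)$ is a factor of $X$ for some morphism $h$. Otherwise $X$ \emph{avoids} $P$. For instance, $xyxyx$ occurs in $\mathtt{alfalfa}$, with $h(x)=\mathtt{a}$ and $h(y)=\mathtt{lf}$.

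A pattern $P$ is \emph{avoidable} if it is avoided by an infinite word over a finite alphabet. The least size of such an alphabet is the \emph{avoidability index} $\lambda(P)$. In this language, the theorem of Thue \cite{Thue} says that $\lambda(xx)=3$. We study the function
$$\Lambda(n)=\max\{\lambda(P): P\text{ is an avoidable pattern with at most $n$ variables}\}.$$

Baker, McNulty, and Taylor \cite{BMT} proved that $\Lambda(n)=O(n)$ and found a pattern of index $4$. Later improvements of their upper bound concern only the constants (see \cite[Chapter 3]{Lothaire} for the bound $2n+4$). The largest index in the published literature is $5$, attained by a pattern of Clark \cite{Clark}, and the boundedness of $\Lambda$ is described as a major open question in \cite{GORS}. Ochem \cite{OchemReversal} obtained arbitrarily large indices in a different model, where variables may also appear reversed.

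Our starting point is the work of D\k{e}bski, Grytczuk, Pawlik, Przyby\l o, and \'{S}leszy\'{n}ska-Nowak \cite{Tangrams} on \emph{tangrams}, the words in which all letters have even multiplicity. They proved that $\Theta(\log k)$ letters are necessary and sufficient to avoid the tangrams that can be rearranged into two equal words after at most $k$ cuts. These tangrams are images of special patterns with at most $k$ variables. Our main result is that a logarithmic alphabet suffices for \emph{every} avoidable pattern.

\begin{theorem}\label{Theorem Upper}
For all $n\geqslant 2$, we have $\Lambda(n)<\log_2n+\log_2\log_2n+14$.
\end{theorem}

Both logarithmic terms are necessary.

\begin{theorem}\label{Theorem Lower}
For all $n\geqslant 2^{50}$, we have $\Lambda(n)>\log_2n+\log_2\log_2n-14$.
\end{theorem}

The two proofs rely on the classical description of unavoidable patterns. Let $\nu(i)$ be the exponent of the largest power of two dividing $i$, and let
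$$Z=\nu(1)\nu(2)\nu(3)\cdots=010201030102010\cdots.$$
The prefix of $Z$ of length $2^r-1$ is the \emph{Zimin word} $Z_r$. Thus $Z_0$ is empty and $Z_{r+1}=Z_r\,r\,Z_r$. Between two odd multiples of $2^r$ there is a multiple of $2^{r+1}$, so \emph{the largest letter of any factor of $Z$ appears in that factor only once}.

\begin{theorem}[Zimin \cite{Zimin}; see also \cite{BEM,Lothaire}]\label{Theorem Zimin}
A pattern is unavoidable if and only if it occurs in $Z$.
\end{theorem}

In particular, a pattern in which every variable appears at least twice is avoidable.

The linear bounds on $\Lambda(n)$ are proved by constructing one word that avoids all avoidable patterns with $n$ variables. This approach cannot give a sublinear bound. Indeed, every infinite word over $n$ letters has a tangram factor \cite[Proposition 1]{Tangrams}, and this factor is itself an avoidable pattern. So our word has to depend on the pattern. It is enough for the dependence to go through a binary key of length $O(n\log n)$, which we find by counting. As in \cite{Tangrams}, the counting is combined with a periodic Zimin word. The main new step converts an occurrence of an arbitrary pattern in our word into either a short description of the key or an occurrence in $Z$.

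This argument also applies to the formulas of Cassaigne \cite{Cassaigne}. A \emph{formula} is a finite nonempty set $F=\{f_1,\ldots,f_m\}$ of patterns, called \emph{fragments}. An \emph{occurrence} of $F$ in $X$ is a single morphism sending all the fragments to factors of $X$. Avoidability and the index are defined as before. With $F$ we associate the pattern
$$P_F=f_1e_1f_2e_2\cdots e_{m-1}f_m,$$
where the $e_i$ are new variables. An infinite word is \emph{recurrent} if each of its factors appears in it infinitely often. Clearly, $F$ occurs in a recurrent word if and only if $P_F$ does. The word $Z$ is recurrent. Moreover, for every infinite word $X$ over a finite alphabet there is a recurrent word all of whose factors are factors of $X$ (see \cite[Chapter 1]{Lothaire}). Hence $F$ and $P_F$ are avoidable over the same alphabets, and Theorem \ref{Theorem Zimin} holds for formulas too. We will deduce Theorem \ref{Theorem Upper} from the following statement.

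\begin{theorem}\label{Theorem Family}
Let $\mathcal F$ be a family of $K\geqslant1$ avoidable formulas, each with at most $n$ variables. If $d$ is a positive integer satisfying
\begin{equation}\label{Equation d}
2^d\geqslant 36nd+2\log_2K,
\end{equation}
then some infinite word over $d+4$ letters avoids all members of $\mathcal F$.
\end{theorem}

The proof of Theorem \ref{Theorem Lower} starts from the observation that, inside $Z$, a formula can force two products of variables to be equal. This has an algorithmic consequence. The reduction procedure of \cite{BEM,Zimin} shows that testing unavoidability is in NP, but the complexity of this task has remained open \cite[Problem 17]{Currie}. Rytter and Shur \cite{RytterShur} report that it is strongly suspected to be NP-complete. We confirm this.

\begin{theorem}\label{Theorem NP}
Deciding whether a given pattern is unavoidable is NP-complete.
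\end{theorem}

The upper bounds are proved in Section \ref{Section Upper}. Section \ref{Section Lower} introduces word equations and contains the lower bound. Theorem \ref{Theorem NP} is proved in Section \ref{Section NP}, and some questions are collected in the last section.

\section{Compression and Zimin words; proofs of Theorems \ref{Theorem Upper} and \ref{Theorem Family}}\label{Section Upper}

Fix $\mathcal F$, $K$, $n$, and $d$ as in Theorem \ref{Theorem Family}. Inequality \eqref{Equation d} implies $d\geqslant9$ and $n<2^d$. Let $b$ be the power of two with $5d\leqslant b<10d$. Then
$$b<2^d\qquad\text{and}\qquad b/2\geqslant 2d+3.$$

Our word will be the periodic word $Z_d\,d\,Z_d\,d\cdots$ with every letter $0$ replaced by a pair of bits. The first bit comes from a \emph{key}, by which we mean a function $\beta$ from the odd residues modulo $2^d$ to $\{0,1\}$. There are $2^{2^{d-1}}$ keys.

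The second bit allows long factors to recognize their position. For $k\geqslant1$, the $k$-th \emph{block} is the set of positions $(k-1)b+1,\ldots,kb$. Let $\odd(k)=k/2^{\nu(k)}$. At the $b/2$ odd positions of the $k$-th block we write, in order, the $b/2$ lowest binary digits of $\odd(k)$. Let $\gamma(i)$ denote the digit written at position $i$. (The sequence $\odd(k)\bmod 4$ is the paperfolding sequence, and we use its analogue for a larger modulus.)

Given a key $\beta$, define $X_\beta=x_1x_2x_3\cdots$ by
$$x_i=\begin{cases}(\beta(i\bmod 2^d),\gamma(i))&\text{if $i$ is odd},\\ \min\{\nu(i),d\}&\text{if $i$ is even}.\end{cases}$$
Its alphabet $\{0,1\}^2\cup\{1,\ldots,d\}$ has $d+4$ letters. Let $\pi$ be the morphism that sends the four pairs to $0$ and fixes the other letters, so that $\pi(X_\beta)=Z_d\,d\,Z_d\,d\cdots$.

\begin{lemma}\label{Lemma Synchronization}
If a word of length $\ell\geqslant3b$ starts in $X_\beta$ at two positions differing by $\delta>0$, then $2^{\nu(\delta)}>4^d\ell$.
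\end{lemma}

\begin{proof}
Let $J$ be the interval occupied by the earlier copy. It contains an odd multiple $i$ of $b$. Since $x_{i+\delta}=x_i=\log_2b<d$, the number $i+\delta$ is also an odd multiple of $b$. Therefore $\delta=be$ for an even integer $e$. Put $t=\nu(e)\geqslant1$.

Let $m$ be the number of blocks contained in $J$. We have $\ell<(m+2)b$, so $m\geqslant2$. Choose $r\geqslant0$ with $2^{r+1}\leqslant m<2^{r+2}$. Then
$$\ell<2mb<2^{r+3}b.$$
Put $s=\min\{r,t-1\}$. Among the $m\geqslant2^{s+1}$ consecutive indices of the blocks in $J$ there is an index $k$ with $\nu(k)=s$. As $t>s$, we also have $\nu(k+e)=s$. The blocks $k$ and $k+e$ carry the same word, so
$$\odd(k+e)-\odd(k)=e/2^s$$
is divisible by $2^{b/2}$. Thus $t-s\geqslant b/2>1$, which forces $s=r$. We conclude that
$$2^{\nu(\delta)}=2^tb\geqslant2^{r+b/2}b>2^{b/2-3}\ell\geqslant4^d\ell,$$
as asserted.
\end{proof}

Suppose that $h$ is an occurrence of a formula $F\in\mathcal F$ in $X_\beta$. Call a variable $v$ of $F$ \emph{long} if $|h(v)|\geqslant3b$, and \emph{short} otherwise. Call $v$ \emph{anchored} if it is long or $h(v)$ contains the letter $d$. If $v$ is anchored, then all copies of $h(v)$ in $X_\beta$ start at the same residue modulo $2^d$. For long variables this follows from Lemma \ref{Lemma Synchronization}. For short ones it holds because the letter $d$ appears only at multiples of $2^d$.

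A fragment is \emph{anchored} if it contains an anchored variable. For every anchored fragment $f=v_1\cdots v_m$, fix one copy of $h(f)$ in $X_\beta$. It splits into $m$ consecutive intervals carrying the words $h(v_1),\ldots,h(v_m)$. We call these intervals \emph{tiles} of $v_1,\ldots,v_m$, respectively. A residue modulo $2^d$ is \emph{covered} by $h$ if some tile of a \emph{short} variable contains a position with this residue. This does not depend on the chosen copies.

\begin{lemma}\label{Lemma Key}
There is a key $\beta$ such that no occurrence of a member of $\mathcal F$ in $X_\beta$ covers all odd residues modulo $2^d$.
\end{lemma}

\begin{proof}
Call a key \emph{bad} if it does not have this property. For each bad key $\beta$, choose a formula $F\in\mathcal F$ and an occurrence $h$ of $F$ in $X_\beta$ covering all odd residues. Record $F$, together with the following data for each of its variables $v$.
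\begin{enumerate}
\item Whether $v$ is long, short and anchored, or not anchored.
\item The length of $h(v)$ modulo $2^d$.
\item If $v$ is anchored, the residue modulo $2^d$ at which the copies of $h(v)$ start.
\item If $v$ is short, the sequence of first coordinates of the pairs in $h(v)$.
\end{enumerate}

This record determines $\beta$. Indeed, in each anchored fragment, item (3) gives the starting residue of at least one tile, and item (2) then gives the starting residues of all the others. For a tile of a short variable, item (4) lists the values of $\beta$ at its consecutive odd positions. So we recover $\beta$ at every covered odd residue, that is, everywhere.

The sequence in (4) has length at most $3b/2<15d$, so there are fewer than $2^{15d}$ possibilities for it. By \eqref{Equation d}, the number of records is at most
$$K\left(3\cdot2^d\cdot2^d\cdot2^{15d}\right)^n<K\cdot2^{18nd}\leqslant2^{2^{d-1}}.$$
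Hence some key is not bad.
\end{proof}

The word $\pi(X_\beta)$ lacks the large letters of $Z$. We now show that they can be inserted at any uncovered residue, consistently for all variables.

\begin{lemma}\label{Lemma Insertion}
If an occurrence $h$ of $F\in\mathcal F$ in $X_\beta$ leaves some odd residue uncovered, then $F$ occurs in $Z$.
\end{lemma}

\begin{proof}
Let $c$ be this residue, with $0<c<2^d$. For $k\geqslant0$, call the position $c+k2^d$ the \emph{gate with index $k$}. No tile of a short variable contains a gate.

For a long variable $v$, let $M_v$ be the least power of two greater than $2^d|h(v)|$. By Lemma \ref{Lemma Synchronization}, any two tiles of $v$ differ by a shift divisible by $2^dM_v$. Such a shift takes gates to gates and preserves their indices modulo $M_v$. So the indices of all gates lying in tiles of $v$ belong to at most $|h(v)|$ residue classes modulo $M_v$. These classes have total density less than $2^{-d}<1/n$. As there are at most $n$ long variables, we may choose a positive integer $\tau$ such that
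\begin{equation}\label{Equation tau}
k+\tau\not\equiv0\pmod{M_v}
\end{equation}
whenever the gate with index $k$ lies in a tile of a long variable $v$.

Write $Z_d=B'B''$ with $|B'|=c$, and let $H_k$ be the letter $d+1+\nu(k+\tau)$. To every position $i$ assign the nonempty word
$$\psi(i)=\begin{cases}\pi(x_i)\,B''H_kB'&\text{if $i$ is the gate with index $k$},\\ \pi(x_i)&\text{if $i$ is not a gate}.\end{cases}$$
For an interval $J$, let $\psi(J)$ be the concatenation of the words $\psi(i)$, $i\in J$, in increasing order of $i$. The interval from $k2^d+1$ to $(k+1)2^d$ is sent to
$$B'\,B''H_kB'\,B''\,d=Z_d\,H_k\,Z_d\,d.$$
Therefore
$$\psi(1)\psi(2)\psi(3)\cdots=Z_d\,H_0\,Z_{d+1}\,H_1\,Z_{d+1}\,H_2\cdots.$$
This is a suffix of $Z$, with $H_k$ standing at position $(k+\tau)2^{d+1}$ of $Z$. So $\psi(J)$ is a factor of $Z$ for every finite interval $J$.

We define a morphism $g$ as follows. If $v$ is short, put $g(v)=\pi(h(v))$. Then $\psi(J)=g(v)$ for each tile $J$ of $v$, because $J$ contains no gates. If $v$ is long, put $g(v)=\psi(J)$ for a tile $J$ of $v$. The choice of the tile does not matter. Indeed, corresponding gates in two tiles of $v$ have indices $k\equiv k'\pmod{M_v}$, and since $M_v$ is a power of two, \eqref{Equation tau} gives $\nu(k+\tau)=\nu(k'+\tau)$. Thus $H_k=H_{k'}$.

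If a fragment $f$ is anchored, then $g(f)=\psi(J)$, where $J$ is the interval occupied by the chosen copy of $h(f)$. If $f$ is not anchored, then $g(f)=\pi(h(f))$ is a factor of $\pi(X_\beta)$ without the letter $d$, hence a factor of $Z_d$. In both cases $g(f)$ is a factor of $Z$, so $g$ is an occurrence of $F$ in $Z$.
\end{proof}

The upper bounds now follow quickly.

\begin{proof}[Proof of Theorem \ref{Theorem Family}]
Take the key $\beta$ from Lemma \ref{Lemma Key}. If some $F\in\mathcal F$ occurred in $X_\beta$, then it would occur in $Z$ by Lemma \ref{Lemma Insertion}. By Theorem \ref{Theorem Zimin}, it would be unavoidable. Hence $X_\beta$ avoids all members of $\mathcal F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem Upper}]
Put $L=\log_2n\geqslant1$ and $d=\lceil L+\log_2L\rceil+9$. Then $2^d\geqslant512nL$ and $d\leqslant12L$, so
\begin{equation}\label{Equation slack}
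2^d\geqslant36nd+80n\log_2n.
\end{equation}
A pattern is a formula with one fragment. By Theorem \ref{Theorem Family} with $K=1$, we get $\Lambda(n)\leqslant d+4<L+\log_2L+14$.
\end{proof}

By \eqref{Equation slack}, the same number of letters suffices for any family of at most $n^{40n}$ avoidable formulas with at most $n$ variables each. This includes the setting of \cite{Tangrams}. A tangram that can be rearranged into two equal words after at most $k$ cuts is an image of a pattern with at most $k$ variables, each appearing exactly twice \cite[Lemma 1]{Tangrams}, and up to renaming there are at most $(2k)^k$ such patterns.

\section{Word equations and saturated words; proof of Theorem \ref{Theorem Lower}}\label{Section Lower}

The \emph{rank} $\rho(U)$ of a nonempty factor $U$ of $Z$ is its largest letter. For nonempty words $U$ and $V$ over any alphabet, write
$$U\prec V\quad\text{if}\quad V=AUBUC\text{ for some nonempty words }A,B,C.$$
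Since the largest letter of a factor of $Z$ appears in it only once,
\begin{equation}\label{Equation rank}
\text{if $V$ is a factor of $Z$ and $U\prec V$, then }\rho(U)<\rho(V).
\end{equation}
We need one more property of $Z$, namely that a context of high rank determines what stands inside it.

\begin{lemma}\label{Lemma Context}
Let $AUB$ and $AVB$ be factors of $Z$, where $A$ and $B$ are nonempty, while $U$ and $V$ may be empty. If all letters of $U$ and $V$ are smaller than $r=\min\{\rho(A),\rho(B)\}$, then $U=V$.
\end{lemma}

\begin{proof}
Let $A'$ be the longest suffix of $A$, and $B'$ the longest prefix of $B$, with all letters smaller than $r$. Then $A'\neq A$ and $B'\neq B$, so each of the words $A'UB'$ and $A'VB'$ fills the space between two consecutive multiples of $2^r$ in $Z$. Both are therefore equal to $Z_r$, and $U=V$.
\end{proof}

A \emph{system} $\mathcal E$ is a finite nonempty set of equations $u=u'$, where $u$ and $u'$ are patterns. A \emph{solution of $\mathcal E$ in} an infinite word $X$ is a morphism $h$ such that, for each equation, $h(u)$ and $h(u')$ are the same factor of $X$. Notice that a trivial equation $u=u$ still requires $h(u)$ to be a factor of $X$. In a system, $u\prec u'$ abbreviates the equation $u'=e\,u\,e'\,u\,e''$, where $e,e',e''$ are variables used nowhere else.

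We turn $\mathcal E$ into a formula $F(\mathcal E)$. For each equation $u=u'$, take two new variables $\mathsf l,\mathsf r$ and the two fragments
$$u\,\mathsf l\,u\,\mathsf r\,u\qquad\text{and}\qquad u'\,\mathsf l\,u'\,\mathsf r\,u'.$$
Let $P(\mathcal E)=P_{F(\mathcal E)}$ be the associated pattern. It has at most four new variables per equation, and its length is linear in the total length of the equations.

\begin{lemma}\label{Lemma Equations}
If $\mathcal E$ has a solution in a recurrent word $X$, then $P(\mathcal E)$ occurs in $X$. Moreover, $P(\mathcal E)$ is unavoidable if and only if $\mathcal E$ has a solution in $Z$.
\end{lemma}

\begin{proof}
Let $h$ be a solution in $X$. For an equation $u=u'$, put $U=h(u)=h(u')$. By recurrence, $X$ has a factor $UAUBU$ with $A,B$ nonempty. Setting $h(\mathsf l)=A$ and $h(\mathsf r)=B$ for every equation, we obtain an occurrence of $F(\mathcal E)$. Hence $P(\mathcal E)$ occurs in $X$. Taking $X=Z$ and using Theorem \ref{Theorem Zimin}, we get one direction of the second assertion.

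Conversely, if $P(\mathcal E)$ is unavoidable, then $F(\mathcal E)$ has an occurrence $h$ in $Z$. Consider an equation $u=u'$. The largest letter of $h(u)h(\mathsf l)h(u)$ appears only once, so $h(\mathsf l)$ has larger rank than $h(u)$. In the same way, each of $h(\mathsf l),h(\mathsf r)$ has larger rank than each of $h(u),h(u')$. Lemma \ref{Lemma Context}, applied to $h(\mathsf l\,u\,\mathsf r)$ and $h(\mathsf l\,u'\,\mathsf r)$, gives $h(u)=h(u')$.
\end{proof}

It remains to find a small system that is solvable in all recurrent words over $q$ letters, but not in $Z$. Call a factorization $W=G_1G_2\cdots G_m$ into nonempty pieces \emph{redundant} if $G_j\prec W$ for all $j$. By \eqref{Equation rank}, no factor of $Z$ has such a factorization.

We want a system that detects a redundant factorization with \emph{at most} $N$ pieces. Since variables cannot be empty, we cover $W$ by $N$ overlapping pairs of pieces and allow a pair to be repeated. Let $\mathcal E_N$ be the following system:
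\begin{align}
p_1\,w\,s_N&=p_i\,x_i\,y_i\,s_i &&(1\leqslant i\leqslant N),\label{Equation pairs}\\
p_1\,w\,s_N&=p_{i+1}\,t_i\,s_i &&(1\leqslant i<N),\label{Equation overlaps}\\
x_i\prec w,&\quad y_i\prec w &&(1\leqslant i\leqslant N).\label{Equation repeated}
\end{align}
It has $11N$ variables, counting those hidden in \eqref{Equation repeated}, and fewer than $4N$ equations. Thus $P(\mathcal E_N)$ has at most $27N$ variables.

\begin{lemma}\label{Lemma System}
The pattern $P(\mathcal E_N)$ is avoidable. It occurs in every recurrent word having a factor with a redundant factorization into at most $N$ pieces.
\end{lemma}

\begin{proof}
Suppose that $h$ is a solution of $\mathcal E_N$ in $Z$. Put $T=h(p_1ws_N)$, $l_i=|h(p_i)|$, and $r_i=|T|-|h(s_i)|$. In $T$, the word $h(w)$ occupies the interval $(l_1,r_N]$. By \eqref{Equation pairs}, the word $h(x_iy_i)$ occupies $(l_i,r_i]$, and by \eqref{Equation overlaps}, we have $l_{i+1}<r_i$.

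Let $j\in(l_1,r_N]$ be the position of the largest letter of $h(w)$, and let $i$ be the least index with $r_i\geqslant j$. Then $l_i<j$. This is clear for $i=1$, and otherwise $l_i<r_{i-1}<j$. So the largest letter of $h(w)$ appears in $h(x_i)$ or in $h(y_i)$, contrary to \eqref{Equation repeated} and \eqref{Equation rank}. By Lemma \ref{Lemma Equations}, the pattern $P(\mathcal E_N)$ is avoidable.

Now let $W=G_1\cdots G_m$ be a redundant factorization of a factor of a recurrent word $X$, with $m\leqslant N$. Necessarily $m\geqslant2$. Choose letters $G_0,G_{m+1}$ such that $G_0WG_{m+1}$ is a factor of $X$. Put $h(w)=W$ and, writing $j=\min\{i,m-1\}$, put
$$h(p_i)=G_0\cdots G_{j-1},\quad h(x_i)=G_j,\quad h(y_i)=G_{j+1},\quad h(s_i)=G_{j+2}\cdots G_{m+1}.$$
Let $h(t_i)=G_{i+1}$ for $i<m-1$, and $h(t_i)=G_{m-1}G_m$ for $i\geqslant m-1$. Then both sides of every equation in \eqref{Equation pairs} and \eqref{Equation overlaps} are sent to $G_0WG_{m+1}$. Redundancy supplies the values of the variables hidden in \eqref{Equation repeated}. So $\mathcal E_N$ has a solution in $X$, and Lemma \ref{Lemma Equations} applies.
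\end{proof}

It is classical that every word of length $2^q$ over $q$ letters has a factor in which no letter appears exactly once (see \cite{OchemDoubled} for a strengthening). A similar recursion gives a redundant factorization into $O(2^q)$ single letters. We save a further factor of $q$ by using longer pieces, in the spirit of Lempel and Ziv \cite{LempelZiv}. This saving accounts for the term $\log_2\log_2n$.

\begin{lemma}\label{Lemma Redundant}
Let $q\geqslant40$. Every infinite word over $q$ letters has a factor with a redundant factorization into at most $161\cdot2^q/q$ pieces.
\end{lemma}

\begin{proof}
Call a nonempty word $W$ \emph{saturated} if $a\prec W$ for each letter $a$ appearing in $W$. Call a finite word \emph{thin} if it has no saturated factor. The empty word is thin, and so is every factor of a thin word.

A nonempty thin word $U$ contains a letter $a$ with $a\not\prec U$. Apart from the first and the last position of $U$, this letter cannot appear at two nonadjacent positions. Hence
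\begin{equation}\label{Equation thin}
U=a^{i}\,U'\,a^{j}\,U''\,a^{k},\qquad i,k\in\{0,1\},\quad j\in\{0,1,2\},
\end{equation}
where $U'$ and $U''$ are thin and do not contain $a$.

\begin{claim}\label{Claim Thin}
For all $s\geqslant r\geqslant1$, the following statements hold.
\begin{enumerate}
\item A thin word with at most $r$ distinct letters has length at most $4(2^r-1)$.
\item There are at most $2^{5\cdot2^r}$ thin words over a fixed alphabet of size $r$.
\item A thin word with at most $s$ distinct letters is a product of at most $4\cdot2^{s-r}-3$ thin words, each with at most $r$ distinct letters.
\end{enumerate}
\end{claim}

All three follow from \eqref{Equation thin}. The maximum length $\ell_r$ in (1) satisfies $\ell_0=0$ and $\ell_r\leqslant2\ell_{r-1}+4$. The number $T_r$ in (2) satisfies $T_0=1$ and
$$T_r\leqslant1+12r\,T_{r-1}^2\leqslant2^{r+3}\,T_{r-1}^2,$$
so $2^{-r}\log_2T_r\leqslant\sum_{j\geqslant1}(j+3)2^{-j}=5$. The number $m_s$ of factors needed in (3) satisfies $m_r=1$ and $m_s\leqslant2m_{s-1}+3$ for $s>r$. This proves the claim.

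By part (1), the given infinite word has a saturated factor. Let $W$ be a shortest one. Deleting its last letter leaves a thin word. Choose $r\geqslant1$ with $q/40<2^r\leqslant q/20$. By part (3), $W$ is a product of at most
$$4\cdot2^{q-r}<160\cdot2^q/q$$
nonempty thin pieces, each with at most $r$ distinct letters. By parts (1) and (2), each piece has length less than $q/5$, and the number of different words among the pieces is at most
$$\binom qr2^{5\cdot2^r}\leqslant q^r2^{q/4}.$$

If a word $G$ is used as a piece at least five times, then its second and fourth copies show that $G\prec W$. Cut all the other pieces into single letters. As $W$ is saturated, the resulting factorization is redundant. The number of new pieces is at most
$$4\cdot\frac q5\cdot q^r2^{q/4}<\frac{q^{r+2}\,2^{q/4}}{q}\leqslant\frac{2^q}{q},$$
because $r+2\leqslant\log_2q$, and $(\log_2q)^2\leqslant3q/4$ for $q\geqslant40$. This proves the lemma.
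\end{proof}

\begin{corollary}\label{Corollary Index}
For every $q\geqslant40$, there is an avoidable pattern with at most $2^{q+13}/q$ variables whose index is greater than $q$.
\end{corollary}

\begin{proof}
Let $N=\lfloor161\cdot2^q/q\rfloor$ and $P=P(\mathcal E_N)$. This pattern has at most $27N<2^{q+13}/q$ variables, and it is avoidable by Lemma \ref{Lemma System}. Given an infinite word $X$ over $q$ letters, take a recurrent word $X'$ all of whose factors are factors of $X$. By Lemmas \ref{Lemma Redundant} and \ref{Lemma System}, $P$ occurs in $X'$, and therefore in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem Lower}]
Put $L=\log_2n\geqslant50$ and $q=\lfloor L+\log_2L\rfloor-14$. Then $q\geqslant40$ and $q\geqslant L/2$, so
$$\frac{2^{q+13}}{q}\leqslant\frac{nL}{2q}\leqslant n.$$
By Corollary \ref{Corollary Index}, we have $\Lambda(n)\geqslant q+1>L+\log_2L-14$.
\end{proof}

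\section{Ranks and betweenness; proof of Theorem \ref{Theorem NP}}\label{Section NP}

An instance of the \emph{betweenness problem} consists of a finite set $S$ and a nonempty list of ordered triples of distinct elements of $S$. It is \emph{satisfiable} if $S$ has a linear order in which $b$ lies between $a$ and $c$ for every listed triple $(a,b,c)$. Opatrny \cite{Opatrny} proved that deciding satisfiability is NP-complete.

Given an instance, we build a system $\mathcal E$ in which the order is represented by ranks. We may assume that each element of $S$ belongs to some triple. Take a variable $x_a$ for every $a\in S$. For every listed triple $(a,b,c)$, take five new variables $y,y',v,v',z$ and the equations
\begin{gather}
y\prec x_a,\qquad y'\prec x_c,\qquad x_b\prec yy',\label{Equation max}\\
x_a\prec v,\qquad x_c\prec v',\qquad z\prec x_b,\qquad vv'=vv',\qquad vzv'=vzv'.\label{Equation min}
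\end{gather}

\begin{lemma}\label{Lemma Betweenness}
The system $\mathcal E$ has a solution in $Z$ if and only if the instance is satisfiable.
\end{lemma}

\begin{proof}
To shorten notation, we identify variables with their values. Suppose that a solution in $Z$ is given, and consider a listed triple $(a,b,c)$. From \eqref{Equation max} and \eqref{Equation rank} we get
$$\rho(x_b)<\max\{\rho(y),\rho(y')\}<\max\{\rho(x_a),\rho(x_c)\}.$$
Both $vv'$ and $vzv'$ are factors of $Z$, and $z$ is nonempty. So Lemma \ref{Lemma Context} implies that $\rho(z)\geqslant\min\{\rho(v),\rho(v')\}$. Together with \eqref{Equation min} and \eqref{Equation rank}, this gives
$$\rho(x_b)>\rho(z)\geqslant\min\{\rho(v),\rho(v')\}>\min\{\rho(x_a),\rho(x_c)\}.$$
Thus $\rho(x_b)$ lies strictly between $\rho(x_a)$ and $\rho(x_c)$. Ordering $S$ by these ranks, with ties broken arbitrarily, we satisfy every triple.

Conversely, suppose that a suitable order exists. Label the elements of $S$ in this order by $10,20,30,\ldots$, let $r(a)$ be the label of $a$, and put $x_a=Z_{r(a)}$. The word $Z_{i+2}$ consists of four copies of $Z_i$ separated by single letters. Its two middle copies show that
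\begin{equation}\label{Equation Zimin}
U\prec V\quad\text{whenever $U$ is a nonempty factor of $Z_i$ and $Z_{i+2}$ is a factor of $V$.}
\end{equation}
Consider first a listed triple with $r(a)<r(b)<r(c)$. Put $i=r(a)+2$, $j=r(b)+2$, and $k=r(c)+2$. Let $y=0$, define $y'$ by $yy'=Z_j$, and let
$$v=Z_i,\qquad z=i\,Z_i,\qquad v'=k\,Z_k.$$
Both $v=Z_i$ and $vz=Z_{i+1}$ are suffixes of $Z_k$, so $vv'$ and $vzv'$ are factors of $Z_{k+1}$. The labels are at least $10$ and differ by at least $10$, so all six relations $\prec$ in \eqref{Equation max} and \eqref{Equation min} follow from \eqref{Equation Zimin}.

If $r(c)<r(b)<r(a)$, apply this construction to $(c,b,a)$, reverse the five words, and exchange $y$ with $y'$ and $v$ with $v'$. This satisfies the equations for $(a,b,c)$, since Zimin words are palindromes and reversal preserves $\prec$. Different triples share only the variables $x_a$, so we obtain a solution of the whole system.
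\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem NP}]
As recalled in the introduction, the problem belongs to NP \cite{BEM,Zimin} (see also \cite{RytterShur}). The pattern $P(\mathcal E)$ can be computed from an instance of the betweenness problem in polynomial time. By Lemmas \ref{Lemma Equations} and \ref{Lemma Betweenness}, it is unavoidable if and only if the instance is satisfiable.
\end{proof}

\section{Closing remarks}

Theorems \ref{Theorem Upper} and \ref{Theorem Lower} give
$$\Lambda(n)=\log_2n+\log_2\log_2n+O(1).$$
By Theorem \ref{Theorem Family}, the same estimate holds for avoidable formulas with at most $n$ variables and any number of fragments. It also holds for avoidable patterns of \emph{length} at most $n$, because $P(\mathcal E_N)$ has length $O(N)$.

Let $n(q)$ be the least number of variables in an avoidable pattern of index greater than $q$. Our results say that $n(q)=\Theta(2^q/q)$. We have not tried to optimize the constants.

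\begin{problem}
Does the sequence $q\,n(q)/2^q$ converge?
\end{problem}

For small $q$ the construction is probably wasteful. By Claim \ref{Claim Thin}, every infinite word over five letters has a saturated factor of length at most $125$. Cutting it into letters, we see that $P(\mathcal E_{125})$ has index at least $6$, and so $n(5)\leqslant3375$.

\begin{problem}
What is the value of $n(5)$?
\end{problem}

Finally, the key in Lemma \ref{Lemma Key} is found by counting, and the proof offers no efficient way of testing whether a given key works.

\begin{problem}
Given an avoidable pattern $P$ with $n$ variables, can one find, in deterministic polynomial time, a number $d=O(\log n)$ and a key $\beta$ such that $X_\beta$ avoids $P$?
\end{problem}

\end{document}
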